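\documentclass[12pt,reqno]{amsart}
\usepackage[headings]{fullpage}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{ptn}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\inst}{inst}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ddiv}{div}
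\newcommand{\A}{\mathbf A}
\newcommand{\PP}{\mathbf P}
\newcommand{\CC}{\mathbf C}
\newcommand{\FF}{\mathbf F}
\newcommand{\LL}{\mathbf L}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\Ql}{\overline{\mathbf Q}_\ell}
\newcommand{\AAA}{\mathscr A}
\newcommand{\BBB}{\mathscr B}
\newcommand{\CCC}{\mathscr C}
\newcommand{\EEE}{\mathscr E}
\newcommand{\GGG}{\mathscr G}
\newcommand{\LLL}{\mathscr L}
\newcommand{\NNN}{\mathscr N}
\newcommand{\OOO}{\mathscr O}
\newcommand{\SSS}{\mathscr S}
\newcommand{\TTT}{\mathscr T}
\newcommand{\HH}{\mathsf H}
\newcommand{\Pv}{\mathsf P}
\newcommand{\fsl}{\mathfrak{sl}}

\begin{document}

\title[Equidistribution of vector bundles along curves]{Equidistribution of vector bundles\\ along curves on projective spaces\\ and toric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the distribution of the pull-back $f^*E$ of a fixed vector bundle on a projective space, or on a smooth projective toric variety, when $f$ runs over the morphisms of large degree from a fixed curve. No group is assumed to act on $E$. If the bundle of trace-free endomorphisms of $E$ is stable, we show that over finite fields of large characteristic these pull-backs equidistribute for the Siegel measure, with a power saving. Over the complex numbers the same formula holds in the weight topology, and the loci where $f^*E$ is prescribed are irreducible of the expected dimension in a linear range. We deduce Manin--Peyre asymptotics for the projective bundle of $E$ in a range of multidegrees where almost all fibres contain no point of the required height.
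\end{abstract}

\maketitle

\section*{Introduction}

A vector bundle on a projective variety attaches a lattice to every rational point, and one may ask how these lattices are distributed when the height grows. For the tautological bundles of Grassmannians the answer goes back to Schmidt \cite{Sch}: they equidistribute for the invariant measure. This was refined by Horesh and Karasik \cite{HK} and carried over to function fields by Horesh and Paulin \cite{HP}. The question also arises in Peyre's study of slopes \cite{Pey}, which led Browning, Horesh and Wilsch to treat the tangent lattices of Grassmannians \cite{BHW}. Over the function field of a curve $C$, a rational point is a morphism $f:C\to X$ and its lattice is the vector bundle $f^*E$, so that one meets a classical theme of algebraic geometry. Theorems of Grauert--M\"ulich type describe $f^*E$ for general $f$ \cite{OSS,Ran,LR}. For the tangent bundle of $\PP^n$, Verdier and Ramella proved that the rational curves with a given splitting type form an irreducible family of the expected dimension \cite{Ver,Ram}; see \cite{Man} for Grassmannians.

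To our knowledge, the existing results on equidistribution, and those on the irreducibility of all such strata, rely on a group acting on the bundle. Without it, the lattices form a very sparse family. For instance, the bundle of relations between $x_0^e,\dots,x_n^e$ produces the orthogonal lattices of those primitive vectors whose coordinates are $e$-th powers.

In this paper we solve the equidistribution problem, over function fields with large constant field, for bundles on which no group is assumed to act. Let $C$ be a smooth projective geometrically connected curve of genus $g$ over $\FF_q$, with zeta function $\zeta_C$. We measure the instability of a vector bundle $\EEE$ on $C$ by
\[
\inst(\EEE)=\mu(\EEE)-\mu_{\min}(\EEE),
\]
and we write $\fsl(E)$ for the bundle of trace-free endomorphisms of $E$. Here is our main result in the case of projective spaces.

\begin{thmintro}
Let $E$ be a vector bundle of rank $r\geqslant 2$ on $\PP^n$, defined over $\mathbf Z[1/a]$ for some $a\geqslant1$, such that $\fsl(E_\CC)$ is slope-stable. There exist $\varepsilon>0$ and $p_0$ with the following property. Let $C$ be a curve over a finite field $\FF_q$ of characteristic at least $p_0$, let $L$ be a line bundle of large degree $d$ on $C$, and let $\EEE$ be a vector bundle of rank $r$ with $\det\EEE\simeq L^{c_1(E)}$ and $\inst(\EEE)\leqslant\varepsilon d$. Then, among the morphisms $f:C\to\PP^n$ with $f^*\OOO(1)\simeq L$, the proportion of those with $f^*E\simeq\EEE$ is
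\[
\frac{q-1}{\#\Aut(\EEE)}\cdot\frac{1+O_{C,E}(q^{-\varepsilon d})}{q^{(r^2-1)(g-1)}\,\zeta_C(2)\cdots\zeta_C(r)} .
\]
\end{thmintro}

The field $\FF_q$ is fixed while $d$ tends to infinity, and the main term is the Siegel measure of $\EEE$. The hypothesis holds for every stable bundle of rank two and for the bundles of relations mentioned above (Remark \ref{rem:examples}). Some hypothesis is necessary, since a direct sum decomposition or a bilinear form on $E$ is inherited by all its pull-backs. The general statement is Theorem \ref{thm:final}. It applies to smooth projective split toric varieties. Over $\CC$ it gives the same formula in the weight topology and extends the theorem of Verdier and Ramella, in the range $\inst(\EEE)\leqslant\varepsilon d$, to all these bundles and to every genus.

Corollary \ref{cor:manin} deduces an asymptotic formula, with Peyre's constant, for curves of given multidegree on the projective bundle of $E$. It applies for example to the variety
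\[
x_0y_0^3+x_1y_1^3+x_2y_2^3+x_3y_3^3=0
\]
of Batyrev and Tschinkel \cite{BT}, in bidegrees $(a,b)$ with $a\geqslant(1-\varepsilon')b$. When $b-a$ is large, almost no $y$ of degree $b$ admits a solution $x$ of degree $a$, and the main term $q^{3a+b}$ is smaller than the square root of the size of the box. We do not reach the whole cone of multidegrees, and we prove nothing over number fields or over small constant fields.

The first section collects facts on weights, vector bundles on curves and perverse sheaves. The second one shows that a non-trivial Hecke functor strictly raises the perverse degree of any complex orthogonal to the local systems. This is a sheaf-theoretic counterpart of the spectral gap behind the equidistribution of Hecke points \cite{COU}. In the third section we compactify the space of morphisms by allowing base points, and we show that each base point acts as such a functor; the local models are in the spirit of \cite{BFGM}. In the last section the weak Lefschetz theorem turns this local information into a global vanishing statement. We pass from there to point counts by means of an exponential bound on Betti numbers, as in \cite{EVW,Saw,DLTT}.

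\section{Preliminaries}

\subsection{Weights}
In this paragraph and the next one, $k$ is either $\FF_q$ or $\CC$. Let $R$ be the Grothendieck ring of mixed Frobenius modules in the first case, and of polarisable rational Hodge structures in the second one. For a $k$-variety $W$ we put
\[
[W]=\sum_i(-1)^i[H^i_c(W_{\bar k})]\in R,\qquad \LL=[\A^1].
\]
We denote by $w(\mathfrak a)$ the largest weight occurring in $\mathfrak a\in R$; over $\CC$ this defines the weight topology of \cite{Bil}. Let $\widehat R$ be the completion in which weights may tend to $-\infty$. The elements $\LL^i-1$ with $i\geqslant1$ are invertible in $\widehat R$. By Deligne's theorems $H^i_c$ has weights at most $i$, so $w([W])\leqslant 2\dim W$. Over $\CC$, the part of weight $2\dim W$ counts the irreducible components of maximal dimension.

\subsection{Vector bundles on a curve}
Fix $r\geqslant 2$ and a line bundle $\Lambda$ on $C$. Let $\Bun$ be the stack of pairs $b=(\EEE,\iota)$, where $\EEE$ has rank $r$ and $\iota:\det\EEE\simeq\Lambda$. It is smooth and connected of dimension $(r^2-1)(g-1)$. Its mass over $\FF_q$, respectively its class in $\widehat R$ over $\CC$, is
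\begin{equation}\label{eq:siegel}
\tau=q^{(r^2-1)(g-1)}\prod_{i=2}^r\zeta_C(i),\qquad\text{resp.}\qquad
\tau=\LL^{(r^2-1)(g-1)}\prod_{i=2}^r Z_C(\LL^{-i}),
\end{equation}
where $Z_C$ is the Kapranov zeta function \cite{HN,BD}. The open substack $\Bun^{\leqslant m}$ defined by $\inst(\EEE)\leqslant m$ is of finite type.

Let $\mu=\deg(\Lambda)/r$. If the Harder--Narasimhan quotients of $\EEE$ have ranks $r_j$ and slopes $\mu_j$, put $e(\EEE)=\sum_j r_j\max(\mu_j-\mu,0)$, so that $e(\EEE)\geqslant\inst(\EEE)$. The corresponding stratum has codimension
\[
\sum_{j<l}r_jr_l(\mu_j-\mu_l+g-1)\geqslant r\,e(\EEE)-r^2,
\]
and over $\FF_q$ its mass is $O(q^{-r\,e(\EEE)})$ \cite{HN,DR}. The number of strata with $e\leqslant t$ is polynomial in $t$. Hence
\begin{equation}\label{eq:tail}
\operatorname{codim}(\Bun\setminus\Bun^{\leqslant m})\geqslant m-r^2,\qquad
\sum_{\inst(b)>m}\frac{q^{e(b)}}{\#\Aut(b)}=O(q^{-m/2}).
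\end{equation}
For semistable bundles of ranks $r',r''$ and slopes $\mu',\mu''$, the space of morphisms from the first to the second has dimension at most $r'r''\max(\mu''-\mu'+1,0)$. It follows that on $\Bun^{\leqslant m}$
\begin{equation}\label{eq:cm}
\dim\Bun+\dim\End(\EEE)\leqslant c(m):=(r^2-1)(g-1)+r^2(rm+1).
\end{equation}

Let $b\in\Bun(S)$ be endowed with a filtration by subbundles. Index it by integers whose sum, weighted by the ranks, is zero. The Rees construction gives a morphism $S\times\A^1\to\Bun$, equal to $b$ over $\Gm$ and to $\operatorname{gr}b$ over $0$. We call it a \emph{degeneration}. When $S$ is a point, this family is constant over every affine open subset of $C$, because the filtration splits there. The next lemma is a quantitative form of the $\A^1$-connectedness of $\Bun$ \cite{HY}.

\begin{lemma}\label{lem:chain}
There is a constant $c_0$, depending only on $C$, and for every $m\geqslant0$ a point $b_m\in\Bun(k)$, with the following property. For every field $K\supset k$, any $b\in\Bun^{\leqslant m}(K)$ is joined to $b_m$ by a finite chain of degenerations over $K$, taken in either direction and contained in $\Bun^{\leqslant m+c_0}$.
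\end{lemma}

\begin{proof}
The curve $C$ has a line bundle of degree one. By Riemann--Roch, a bundle of slope $\mu'$ on $C_K$ therefore has a line subbundle of degree at least $\mu'-g$. All quotients of $b$ have slope at least $\mu-m$, so $b$ degenerates to a sum of line bundles of degree at least $\mu-m-g$.

Let $p$ be a closed point of $C$, of degree $d$, and fix a line bundle $\NNN$ on $C$ of degree $\lfloor\mu-m\rfloor-4g-2d$. Let $\NNN'$ and $\NNN''$ have degree at least $\mu-m-g$. Twisting $\NNN'\otimes\NNN^{-1}$ down by a multiple of $p$ until its degree lies in $[g,g+d)$, we find a non-zero section of it whose zeros are supported on a divisor $Z$ of degree less than $g+2d$. By Riemann--Roch, $\NNN''\otimes\NNN^{-1}$ has a section which is invertible on $Z$. So $\NNN$ is a subbundle of $\NNN'\oplus\NNN''$, which degenerates to $\NNN\oplus(\NNN'\otimes\NNN''\otimes\NNN^{-1})$. After $r-1$ such steps we reach $b_m=\NNN^{\oplus(r-1)}\oplus(\Lambda\otimes\NNN^{1-r})$, on which all choices of $\iota$ are isomorphic. Every bundle of the chain is an iterated extension of line bundles of degree at least $\deg\NNN$.
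\end{proof}

\subsection{Perverse sheaves}\label{par:perverse}
In this paragraph the base field is algebraically closed. We use constructible $\Ql$-complexes on algebraic stacks \cite{BBD,LO}. On a smooth equidimensional stack $S$ we write $K\in\Pv^{\geqslant a}$ if $K[\dim S]\in{}^pD^{\geqslant a}$. We call \emph{perverse} the objects of the corresponding heart, so that lisse sheaves are perverse. We shall use the following properties.
\begin{enumerate}
\item[(P1)] The stalks of an object of $\Pv^{\geqslant a}$ lie in degrees at least $a$.
\item[(P2)] Smooth pull-back is exact. If the fibres are non-empty and geometrically connected, it is fully faithful on perverse sheaves and its image is stable under subquotients \cite[4.2.5, 4.2.6.2]{BBD}.
\item[(P3)] If $f:S\to S'$ is representable of finite type with fibres of dimension at most $d$, then $Rf_*\Pv^{\geqslant a}\subset\Pv^{\geqslant a+\dim S-\dim S'-d}$ \cite[4.2.4]{BBD}.
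\item[(P4)] If $S$ is connected, a perverse sheaf $P$ whose stalks all have the same Betti numbers is lisse.
\end{enumerate}
For (P4), let $j$ be the inclusion of a dense open subset on which $P$ is lisse. Then $P$ is a sheaf, and it embeds in $j_*j^*P$ by the cosupport condition. The stalks of $j_*j^*P$ thus have full rank, which means that $j^*P$ is everywhere unramified.

We need the following form of the weak Lefschetz theorem.

\begin{lemma}\label{lem:lefschetz}
Let $\Gm$ act linearly with positive weights on a vector space $V$ and put $\mathscr P=[(V\setminus0)/\Gm]$. Let $V'\subset V$ be a graded subspace of codimension at most $\kappa$ and $Z\subset V$ a closed cone of codimension at least $\delta$. If $K\in\Pv^{\geqslant a}(\mathscr P)$ has stalks in degrees at least $a'$ at the points of $V'\setminus Z$, then $R\Gamma(\mathscr P,K)$ lies in degrees at least $\min(a',a+\delta-\kappa)$.
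\end{lemma}

\begin{proof}
Let $N=\dim V$. Choose $N-\delta$ homogeneous polynomials of positive degree with no common zero on $Z\setminus0$. Together with the equations of $V'$ they define a closed substack $W$, and $R\Gamma(W,K)$ lies in degrees at least $a'$. The complement of $W$ is covered by $N-\delta+\kappa$ open substacks, all of whose intersections are quotients of affine schemes by finite group schemes. By Artin's theorem \cite[4.1]{BBD}, the compactly supported cohomology of $K$ on each intersection lies in degrees at least $a+N-1$. By Mayer--Vietoris, $R\Gamma_c(\mathscr P\setminus W,K)$ lies in degrees at least $a+N-1-(N-\delta+\kappa-1)$. We conclude since $\mathscr P$ is proper.
\end{proof}

\section{A spectral gap for Hecke functors}

In this section $k$ is algebraically closed, of any characteristic. Our aim is Proposition \ref{ptn:gap}.

\subsection{Modifications}
Let $\Delta$ be an effective divisor on $C$ and $\omega$ a generator of $\Lambda(-\Delta)|_\Delta$. Let $\BBB_\Delta$ be the stack of rank $r$ bundles $F$ endowed with an isomorphism $\det F\simeq\Lambda(-\Delta)$ and with a trivialisation $\theta$ of $F|_\Delta$ of determinant $\omega$. It is smooth and connected, and $\BBB_0=\Bun$. Let $\Gr_\Delta$ be the projective scheme of lattices
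\[
\OOO^r\subset\lambda\subset\OOO(\Delta)^r,\qquad\det\lambda=\OOO(\Delta).
\]
Suppose that $\Delta=\Delta'+\Delta''$ with disjoint supports. For $F\in\BBB_\Delta$ and $\lambda\in\Gr_{\Delta''}$, let $F_\lambda\subset F(\Delta'')$ be the preimage of $\lambda/\OOO^r$, where $F(\Delta'')/F$ is identified with $\OOO(\Delta'')^r/\OOO^r$ through $\theta$. This defines a morphism
\[
h:\Gr_{\Delta''}\times\BBB_\Delta\to\BBB_{\Delta'},\qquad(\lambda,F)\mapsto F_\lambda .
\]

\begin{lemma}\label{lem:smooth}
The morphism $(\pr_1,h):\Gr_{\Delta''}\times\BBB_\Delta\to\Gr_{\Delta''}\times\BBB_{\Delta'}$ is smooth, with non-empty connected fibres. It remains smooth when the divisors and $\omega$ vary in a family.
\end{lemma}

\begin{proof}
Both sides are smooth over the space of parameters, so we may fix the divisors, $\omega$ and $\lambda$. The tangent map
\[
H^1(C,\fsl(F)(-\Delta))\to H^1(C,\fsl(F_\lambda)(-\Delta'))
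\]
is induced by an inclusion with torsion cokernel, hence is surjective. Fix a formal lift of $\omega$. Every point of the fibre over $\EEE$ comes from an isomorphism, with this determinant, between the completions of $\lambda$ and $\EEE$ along $\Delta''$. It only depends on this isomorphism modulo $2\Delta''$. So the fibre is the image of a torsor under the connected group $\SL_r(\OOO_{2\Delta''})$.
\end{proof}

The first assertion of the next lemma is the usual uniformisation theorem \cite{DS}.

\begin{lemma}\label{lem:unif}
Let $z\in C(k)$ lie outside $\Delta$ and let $K\supset k$ be a field. Any two $K$-points of $\BBB_\Delta$ are isomorphic over $(C\setminus z)_K$. Consequently, a lisse sheaf on $\BBB_\Delta$ becomes constant after pull-back by any morphism $\A^1\to\BBB_\Delta$.
\end{lemma}

\begin{proof}
Over the Dedekind scheme $(C\setminus z)_K$, both bundles are isomorphic to $\OOO^{r-1}\oplus\Lambda(-\Delta)$, compatibly with determinants. The group $\SL_r(\OOO_\Delta\otimes K)$ is generated by elementary matrices, and these lift to automorphisms. So the trivialisations can be matched as well.

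Apply this to the generic point of $\A^1$ and to a fixed $F_0\in\BBB_\Delta(k)$. The generic member of the family becomes a sheaf lying between $F_0(-nz)$ and $F_0(nz)$ for some $n$. Quot schemes being proper, it extends to a morphism $\PP^1\to\BBB_\Delta$, along which every lisse sheaf is constant. Finally, a lisse sheaf on $\A^1$ which is generically constant is constant.
\end{proof}

\begin{lemma}\label{lem:invariant}
Assume that $\Delta''$ is supported at one point $z$, and let $\lambda\neq\lambda'$ in $\Gr_{\Delta''}(k)$. Let $\varphi$ be a function on the isomorphism classes of $\BBB_{\Delta'}(k)$ such that $\varphi(F_\lambda)=\varphi(F_{\lambda'})$ for all $F\in\BBB_\Delta(k)$. Then $\varphi$ is constant.
\end{lemma}

\begin{proof}
Fix $F$ and a formal trivialisation at $z$ lifting $\theta$. Let $t$ be a uniformiser at $z$. For $\alpha\in G=\SL_r(k((t)))$, let $\alpha F$ be obtained by replacing the standard lattice and its basis by their images under $\alpha$. The bundle $(\alpha F)_\lambda$ has lattice $\alpha\lambda$ at $z$. The function $\alpha\mapsto\varphi((\alpha F)_\lambda)$ is thus right invariant under the stabiliser of $\lambda$ and, by assumption, under that of $\lambda'$. These are distinct conjugates of $\SL_r(k[[t]])$, which is a maximal subgroup of $G$ by the theory of Tits systems \cite{IM}. They generate $G$, so the function is constant. By Lemma \ref{lem:unif}, every point of $\BBB_{\Delta'}(k)$ is of the form $(\alpha F)_\lambda$.
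\end{proof}

\subsection{Hecke functors}

\begin{defn}
A \emph{kernel} at $\Delta''=nz$ is a pair $(Y,\SSS)$, where $Y$ is a non-empty scheme finite over $\Gr_{nz}$ and $\SSS$ is a constructible complex on $Y$, in non-negative degrees, with $\mathcal H^0(\SSS)=\Ql$. It is \emph{mixing} if $Y$ has no isolated point. Its Hecke functor sends a complex $K$ on $\BBB_{\Delta'}$ to the complex
\[
\HH K=R\pr_{2*}(\pr_1^*\SSS\otimes h^*K)
\]
on $\BBB_{\Delta'+nz}$, the projections being those of $Y\times\BBB_{\Delta'+nz}$.
\end{defn}

\begin{ptn}\label{ptn:onestep}
If $K\in\Pv^{\geqslant a}$ then $\HH K\in\Pv^{\geqslant a}$. If moreover the kernel is mixing and $\RHom(\LLL,K)=0$ for every lisse sheaf $\LLL$, then $\HH K\in\Pv^{\geqslant a+1}$.
\end{ptn}

\begin{proof}
We may assume $a=0$. Stratify $Y$ by smooth connected subschemes $i_\nu:Y_\nu\to Y$ such that $i_\nu^!\SSS$ has lisse cohomology sheaves. These lie in non-negative degrees. By Lemma \ref{lem:smooth}, the restriction $h_\nu$ of $h$ to $Y_\nu\times\BBB_\Delta$ is smooth with connected fibres. By the same lemma and the K\"unneth formula, the exceptional restriction of $\pr_1^*\SSS\otimes h^*K$ to $Y_\nu\times\BBB_\Delta$ is
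\[
K_\nu=\pr_1^*i_\nu^!\SSS\otimes h_\nu^*K\in\Pv^{\geqslant0}.
\]
By adjunction, $\RHom(Q,\HH K)$ is an iterated extension of the complexes $\RHom(\pr_2^*Q,K_\nu)$. For $Q\in\Pv^{\leqslant0}$ they all lie in non-negative degrees, which proves the first assertion.

Let $P$ and $Q$ be the perverse cohomology sheaves of degree zero of $K$ and $\HH K$, and assume $Q\neq0$. Since $\Hom(Q,\HH K)\neq0$, for some $\nu$ there is a non-zero morphism
\[
\pr_2^*Q\longrightarrow\pr_1^*\mathcal H^0(i_\nu^!\SSS)\otimes h_\nu^*P .
\]
The lisse sheaf $\mathcal H^0(i_\nu^!\SSS)$ consists of the germs of the constant sheaf of $Y$ which are supported on $Y_\nu$. As it is non-zero, it equals $\Ql$ and $Y_\nu$ is open in $Y$. The kernel being mixing, $Y_\nu$ has positive dimension, so its image in $\Gr_{nz}$ contains two distinct lattices.

By (P2), the image of the above morphism can be written both as $\pr_2^*Q'$ and as $h_\nu^*P'$, with $P'$ a non-zero perverse subsheaf of $P$. Lemma \ref{lem:invariant} then applies to the Betti numbers of the stalks of $P'$, and $P'$ is lisse by (P4). The morphism $P'\to P\to K$ is non-zero, which is a contradiction.
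\end{proof}

\begin{ptn}\label{ptn:gap}
Let $a:\A^1\to\Bun^{\leqslant m}$ be a degeneration, let $\mathscr F$ be the extension by zero to $\A^1$ of the constant sheaf on $\Gm$, and put $\GGG=Ra_*\mathscr F$, a complex on $\Bun$. Let $\HH_1,\dots,\HH_n$ be the Hecke functors of kernels at distinct points, at least $s$ of which are mixing. Then
\[
\HH_n\cdots\HH_1\GGG\in\Pv^{\geqslant s-c(m)} .
\]
\end{ptn}

\begin{proof}
The sheaf $\mathscr F$ is perverse and the fibre of $a$ over $(\EEE,\iota)$ has dimension at most $1+\dim\End(\EEE)$. So $\GGG\in\Pv^{\geqslant-c(m)}$ by (P3) and \eqref{eq:cm}. In view of Proposition \ref{ptn:onestep}, it suffices to prove that $\RHom(\LLL,\HH_l\cdots\HH_1\GGG)=0$ for all $l\geqslant0$ and all lisse $\LLL$.

Let $\Delta$ be the sum of the first $l$ divisors, $Y$ the product of the first $l$ schemes and $\SSS$ the exterior product of their complexes. By proper base change,
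\[
\HH_l\cdots\HH_1\GGG=R\pr_{2*}(\pr_1^*\SSS\otimes h^*\GGG),\qquad h:Y\times\BBB_\Delta\to\Bun .
\]
Put $W=(Y\times\BBB_\Delta)\times_{\Bun}\A^1$. By Lemma \ref{lem:smooth}, smooth base change and the K\"unneth formula,
\[
\RHom(\LLL,\HH_l\cdots\HH_1\GGG)=R\Gamma\bigl(W,\LLL^\vee\otimes(\SSS\boxtimes\mathscr F)\bigr).
\]
A point of $W$ over $(y,t)\in Y\times\A^1$ is a subsheaf $F$ of the bundle $a(t)$ containing $a(t)(-\Delta)$, together with a trivialisation of $F|_\Delta$. These data, and the conditions they must satisfy, only involve the restriction of $a(t)$ to $2\Delta$. This restriction is constant in $t$, so $W\simeq W_0\times\A^1$ over $Y\times\A^1$.

By Lemma \ref{lem:unif}, $\LLL$ is constant on every line $\{w\}\times\A^1$. It is therefore pulled back from $W_0$. Indeed, modulo each power of $\ell$, consider the finite \'etale scheme of isomorphisms between $\LLL$ and the pull-back of $\LLL|_{W_0\times0}$. The fibrewise connected components of the identity section form an open subscheme of it \cite[15.6.5]{EGA}, which maps isomorphically to $W_0\times\A^1$. The result now follows from the K\"unneth formula and from $R\Gamma(\A^1,\mathscr F)=0$.
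\end{proof}

\section{Curves on toric varieties}

\subsection{The setting}\label{par:setting}
Let $X$ be a smooth projective split toric variety over $k$, with invariant prime divisors $(D_i)_{i\in I}$. Write $X=U/T$, where $T$ is the torus with character group $\Pic(X)$ and $U\subset\A^I$ is an open subset whose complement has codimension at least two \cite{Cox}. For a class $\beta\in\Pic(X)^\vee$, which is also a cocharacter of $T$, put $\beta_i=\langle\beta,D_i\rangle$ and $|\beta|=\sum_i\beta_i$.

A $T$-torsor $\TTT$ on $C$ attaches a line bundle $\TTT(D)$ to every $D\in\Pic(X)$, and so has a degree $\beta\in\Pic(X)^\vee$. We assume $\beta_i\geqslant2g$ for all $i$ and put
\[
L_i=\TTT(D_i),\qquad V=\bigoplus_{i\in I}H^0(C,L_i),\qquad N=\dim V .
\]
Let $M\subset V$ be the dense open subset of those $x$ with $x(C)\subset U$. The quotient $M/T$ parametrises the morphisms $C\to X$ which pull the torsor $U\to X$ back to $\TTT$.

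Let $E$ be a vector bundle of rank $r\geqslant2$ on $X$, and let $\Lambda=\TTT(\det E)$. We write $x^*E$ for the pull-back of $E$ by the morphism defined by $x$. We shall study the morphism
\[
\pi:M\to\Bun,\qquad x\mapsto x^*E,
\]
whose smooth locus is denoted by $M^\circ$.

The determinant of the pull-back $E_U$ of $E$ to $U$ has a tautological trivialisation. Consider the pairs $(v,\nabla)$, where $v$ is a vector field on $U$ and $\nabla$ is a derivation of $E_U$ with symbol $v$ which kills this trivialisation. The $T$-invariant pairs form a vector bundle on $X$, the Atiyah bundle
\begin{equation}\label{eq:atiyah}
0\to\fsl(E)\to\AAA\to\bigoplus_{i\in I}\OOO(D_i)\to0 .
\end{equation}
It does not change when $E$ is twisted by a line bundle.

\begin{defn}
A class $\beta^0$ is \emph{free} for $E$ if there is a morphism $\gamma:\PP^1_{\bar k}\to X$ of class $\beta^0$ such that $\gamma^*\AAA$ is ample. In this case $\beta^0_i>0$ for all $i$.
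\end{defn}

Let $\widehat E$ be the reflexive extension of $E_U$ to $\A^I$. If it is locally free at the origin, the graded Nakayama lemma shows that $E$ is a sum of line bundles. Then \eqref{eq:atiyah} splits, and no class is free.

\subsection{Existence of free classes}
The next statement follows from the argument of Grauert and M\"ulich.

\begin{ptn}\label{ptn:free}
Assume $k=\CC$. Let $\beta$ be a class with $\beta_i>0$ for all $i$, such that $\fsl(E)$ is stable for the degree $\langle\beta,c_1(\cdot)\rangle$. Then every large multiple of $\beta$ is free.
\end{ptn}

\begin{proof}
We first show that every non-zero torsion-free quotient $Q$ of $\AAA$ has positive degree. Let $Q'$ be the image of $\fsl(E)$ in $Q$. By stability $\deg Q'\geqslant0$, with equality only if $Q'$ is zero or $\fsl(E)$. The sheaf $Q/Q'$ is a quotient of $\bigoplus\OOO(D_i)$, and non-zero effective divisors have positive degree. So $\deg(Q/Q')\geqslant0$, with equality only if $Q/Q'$ is supported in codimension two. If $\deg Q\leqslant0$, the sequence \eqref{eq:atiyah} therefore splits outside codimension two, hence everywhere. Then $\widehat E$ carries a connection, so it is locally free and $E$ is a sum of line bundles. This contradicts the stability of $\fsl(E)$.

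Now take $C=\PP^1$ and $\TTT$ of degree $n\beta$. Let $M'\subset M$ be the open subset where $x^*\AAA$ has its generic splitting type. The evaluation map $\PP^1\times M'\to\PP^1\times X$ is smooth with irreducible generic fibre. On each curve $\PP^1\times\{x\}$, its relative tangent bundle is an extension of a trivial bundle by copies of $\OOO(-1)$. Suppose that two consecutive degrees of the splitting type differ by at least two. The second fundamental form of the corresponding subbundle then vanishes along the fibres, so the subbundle descends to $\PP^1\times X$ \cite[Ch.~II, Lemma 2.1.2]{OSS}. Being invariant under $\SL_2$, it descends to a saturated subsheaf of $\AAA$.

Take the lowest such gap, if there is one. A general curve avoids any given subset of codimension two. So the summands below the gap form the pull-back of a torsion-free quotient of $\AAA$, and their degrees add up to at least $n$. If there is no gap, the same holds for the set of all summands. Consecutive degrees differ by at most one, so the smallest is at least $n/\rho-\rho$, where $\rho$ is the rank of $\AAA$. This is positive for $n>\rho^2$.
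\end{proof}

\begin{remark}\label{rem:examples}
Let $X=\PP^n_\CC$ with $n\geqslant2$. If $E$ is stable of rank two, then $\fsl(E)$ is polystable of rank three and has no non-zero section, so it is stable.

Next, let $F_0,\dots,F_n$ be forms of degree $e\geqslant1$ without common zero and let $E$ be the kernel of $(F_i):\OOO^{n+1}\to\OOO(e)$. Then $E=F^*(\Omega^1(1))$ for a finite endomorphism $F$ of $\PP^n$. The irreducible homogeneous bundle $\fsl(\Omega^1)$ is stable, so its pull-back $\fsl(E)$ is polystable \cite[\S3.2]{HL}. This pull-back is simple, because $F_*\OOO$ is the sum of $\OOO$ and of negative line bundles. Hence $\fsl(E)$ is stable.
\end{remark}

\subsection{Local structure at base points}\label{par:local}
Until the end of this section $k$ is algebraically closed. We fix a free class $\beta^0$ and a curve $\gamma$ as in the definition. Twisting $E$, we assume that it is globally generated with ample determinant. Choose $\sigma:\OOO^r\to E$ such that $u=\det\sigma$ is not identically zero on $\gamma$. We view $u$ as a homogeneous polynomial on $\A^I$. It vanishes outside $U$, since $\det E$ is ample.

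For $n\geqslant0$ we introduce three spaces.
\begin{itemize}
\item The scheme $J_n$ parametrises the pairs $(\Delta,y)$, where $\Delta$ is an effective divisor of degree $n$ and $y$ is a section of $\bigoplus L_i$ over $2\Delta$ such that $u(y)$ generates $\Lambda(-\Delta)/\Lambda(-2\Delta)$.
\item The stack $\BBB^{(n)}$ is smooth over $J_n$, and its fibre over $(\Delta,y)$ is $\BBB_\Delta$, taken with $\omega=u(y)$.
\item The scheme $V_n$ parametrises the pairs $(x,\Delta)\in V\times\Sym^nC$ such that $u(x)\neq0$, $x(C\setminus\Delta)\subset U$ and $\ddiv u(x)=\Delta+\Delta^c$, with $\Delta^c$ effective and disjoint from $\Delta$. It is \'etale over $V$.
\end{itemize}
Given $(x,\Delta)\in V_n$, use $\sigma$ to glue $x^*E$ on $C\setminus\Delta$ with $\OOO^r$ on $C\setminus\Delta^c$. We obtain a bundle $F(x,\Delta)$ with determinant $\Lambda(-\Delta)$, trivialised near $\Delta$. This defines a $T$-equivariant morphism
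\[
\Psi:V_n\to\BBB^{(n)},\qquad(x,\Delta)\mapsto\bigl(\Delta,\,x|_{2\Delta},\,F(x,\Delta)\bigr).
\]

\begin{defn}
A point $x\in V$ is \emph{tame} if $\Psi$ is smooth at $(x,\Delta)$ for some $\Delta$. The points which are not tame form a closed $T$-stable subset $Z\subset V$.
\end{defn}

\begin{ptn}\label{ptn:local}
One has $M\setminus Z\subset M^\circ$. Let $\GGG$ be as in Proposition \ref{ptn:gap} and let $j:M^\circ\to V$ be the inclusion. If $x$ is tame and all its coordinates vanish at $s$ distinct points of $C$, then the stalk of $Rj_*\pi^*\GGG$ at $x$ lies in degrees at least $s-c(m)$.
\end{ptn}

\begin{proof}
Let $\Psi$ be smooth at $(x,\Delta)$, with $\Delta=\sum_zn_zz$. The addition map $\prod_z\Sym^{n_z}C\to\Sym^nC$ is \'etale at $(n_zz)_z$. After this base change, we get a connected \'etale neighbourhood $W$ of $x$ on which $\Psi$ is smooth, and a smooth morphism $W\to\prod_zJ_{n_z}$. Let $J_z$ be the image of $W$ in $J_{n_z}$. It is open, smooth and irreducible.

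Let $J_z^\circ\subset J_z$ be the dense open subset of pairs $(\Delta_z,y)$ with $y(\Delta_z)\subset U$. For $w\in W$ lying over it, $\sigma^{-1}(w^*E)$ defines near $\Delta_z$ a lattice $\lambda_z\in\Gr_{\Delta_z}$. This lattice only depends on $(\Delta_z,y)$. Indeed, choose generating sections of $E$. The adjugate of $\sigma$ turns them into the columns of a matrix of polynomials, and $\lambda_z(-\Delta_z)$ is generated by the values of these columns at $w$ together with $\OOO(-\Delta_z)^r$. By smooth descent, $\lambda_z$ is a section over $J_z^\circ$ of the projective $J_z$-scheme with fibres $\Gr_{\Delta_z}$.

Let $\widetilde J_z$ be the normalisation of the closure of this section, let $i_z:J_z^\circ\to\widetilde J_z$ be the inclusion, and let $Y_z$ be the fibre of $\widetilde J_z$ over the image of $x$. Put $\SSS_z=(Ri_{z*}\Ql)|_{Y_z}$. By normality $\mathcal H^0(\SSS_z)=\Ql$, so $(Y_z,\SSS_z)$ is a kernel at $n_zz$.

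Let $\widetilde W$ be the base change of $W$ to $\prod_z\widetilde J_z$. By the smoothness of $\Psi$ and Lemma \ref{lem:smooth}, the morphism
\[
\widetilde W\to\prod_z\widetilde J_z\times\Bun,\qquad(w,\lambda)\mapsto(\lambda,F(w)_\lambda)
\]
is smooth. The preimage $W^\circ$ of $\prod_zJ_z^\circ\times\Bun$ is the preimage of $M$ in $W$, and the second component restricts to $\pi$ on it. In particular $\pi$ is smooth on $W^\circ$, which proves the first assertion. By smooth base change and the K\"unneth formula, the direct image of $\pi^*\GGG$ under $W^\circ\to\widetilde W$ is the pull-back of $(\boxtimes_zRi_{z*}\Ql)\boxtimes\GGG$. Proper base change for $\widetilde W\to W$ now gives
\[
(Rj_*\pi^*\GGG)_x=\Bigl(\bigl(\textstyle\prod_z\HH_z\bigr)\GGG\Bigr)_{F(x,\Delta)},
\]
where $\HH_z$ is the Hecke functor of $(Y_z,\SSS_z)$.

By Proposition \ref{ptn:gap} and (P1), it remains to show that this kernel is mixing when $x(z)=0$; note that such a point $z$ belongs to $\Delta$. Suppose that $Y_z$ has an isolated point. By Zariski's main theorem, $\lambda_z$ extends to a neighbourhood of the image of $x$. It then defines a vector bundle on a neighbourhood $\Omega$ of $(z,x)$ in $C\times W$. Trivialising the $L_i$ near $z$, we get a smooth evaluation map $\ev:\Omega\to\A^I$. Our bundle agrees with the reflexive sheaf $\ev^*\widehat E$ outside the part of the universal divisor $\Delta_z$ lying over $J_z\setminus J_z^\circ$, which has codimension at least two. So $\ev^*\widehat E$ is locally free, and $\widehat E$ is locally free at $\ev(z,x)=0$. We saw in \S\ref{par:setting} that this contradicts the existence of a free class.
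\end{proof}

\subsection{Most points are tame}

\begin{ptn}\label{ptn:codim}
There exist an open cone $\CCC$ containing $\beta^0$ and a real number $\varepsilon_0>0$, both independent of $C$, such that $Z$ has codimension at least $\varepsilon_0|\beta|$ in $V$ whenever $\beta\in\CCC$ and $|\beta|$ is large.
\end{ptn}

\begin{proof}
We start with a criterion for tameness. Where $u\neq0$, the frame $\sigma$ identifies a section of $\AAA$ with a pair $(v,\phi)$, where $\phi$ is an $r\times r$ matrix of trace $v(u)/u$. For $(x,\Delta)\in V_n$, let $\AAA(x,\Delta)$ be the bundle on $C$ which equals $x^*\AAA$ outside $\Delta$ and which consists, near $\Delta$, of the pairs with $v\in\bigoplus L_i(-2\Delta)$ and $\phi\equiv0$ modulo $\Delta$. For such a $v$ one has $v(u)/u\in\OOO(-\Delta)$, so there is an exact sequence
\[
0\to\fsl(F(x,\Delta))(-\Delta)\to\AAA(x,\Delta)\to\bigoplus_iL_i(-2\Delta)\to0 .
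\]
A local lift of $v$ trivialises the first order deformation of $F(x,\Delta)$ in the direction $v$, compatibly with the determinant and with the trivialisation on $\Delta$. The connecting map is therefore, up to sign, the differential of $\Psi$ along the fibres over $J_n$. If $H^1(C,\AAA(x,\Delta))=0$, this map is surjective. Moreover $H^1(C,L_i(-2\Delta))=0$, so that $V_n\to J_n$ is smooth at $(x,\Delta)$. Hence $x$ is tame.

Next we construct tame points. Let $\xi_1,\dots,\xi_t$ be non-zero generators of the monoid of classes $\beta$ with all $\beta_i\geqslant0$; they generate the group $\Pic(X)^\vee$. Put $\xi_0=\beta^0$. For a large integer $l$, choose a separable morphism $C\to\PP^1$ of degree $l$ which is unramified above the zeros of $\gamma^*u$. Let $f$ be its composite with $\gamma$, with coordinates $(f_i)$. Let $H_0,\dots,H_t$ be effective divisors, of total degree $d$, defined by sections $h_0,\dots,h_t$. Suppose that
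\[
x=\Bigl(f_i\prod_{\nu=0}^th_\nu^{\langle\xi_\nu,D_i\rangle}\Bigr)_{i\in I}
\]
belongs to $V$, which means that $\TTT$ is the twist of $f^*U$ by $\sum_\nu\xi_\nu\otimes H_\nu$. Then $x$ defines the morphism $f$ outside the $H_\nu$. Let $\Delta$ be the part of $\ddiv u(x)$ supported on the $H_\nu$. There is a constant $K$, depending only on $X$, $E$, $\sigma$ and $\gamma$, such that
\[
\deg\Delta\leqslant Kd\qquad\text{and}\qquad f^*\AAA(-K\Delta)\subset\AAA(x,\Delta).
\]
The first bound holds because the zeros of $u(f)$ have multiplicity at most $\deg\gamma^*\det E$. The second holds because $f^*\OOO(D_i)\subset L_i$ and because the map $(v,\nabla)\mapsto\phi$ has a pole of bounded order along $u=0$. Now $f^*\AAA$ is a sum of line bundles of degree at least $l$. So $x$ is tame as soon as
\begin{equation}\label{eq:tame}
l-K^2d>2g-2 .
\end{equation}

Let $\eta>0$ be small, and let $\CCC$ be the cone of those $\beta$ for which there is a real $n>0$ with $|\beta_i-n\beta^0_i|<\eta n$ for all $i$. Put $l=\lfloor(1-4\eta)n\rfloor$ and $\delta=\lfloor\eta n\rfloor$. The class $\beta'=\beta-(l+\delta+g)\beta^0$ satisfies
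\[
2\eta n-O(1)\leqslant\beta'_i\leqslant(3\beta_i^0+1)\eta n+O(1).
\]
For large $n$ we can thus write $\beta'=\sum_{\nu\geqslant1}d_\nu\xi_\nu$ with $d_\nu\geqslant g$ and $\sum d_\nu\leqslant|\beta'|$. Fix a line bundle $\NNN$ of degree $\delta+g$. Line bundles of degree at least $g$ are effective, and the $\xi_\nu$ generate $\Pic(X)^\vee$. So we can choose $H_\nu$ of degree $d_\nu$, for $\nu\geqslant1$, in such a way that the above point $x=x(h_0)$ belongs to $V$ for all $h_0\in H^0(C,\NNN)$. If $\eta$ is small enough in terms of $K$ and $\beta^0$, then \eqref{eq:tame} holds for large $n$, and $x(h_0)$ is tame for all $h_0\neq0$.

Let $\Gm$ act on $V$ through $\beta^0$. The map $h_0\mapsto x(h_0)$ is equivariant and vanishes only at the origin, hence is finite. Its image is a closed cone of dimension greater than $\delta$ which meets $Z$ only at the origin. All components of $Z$ contain the origin and $V$ is smooth. Therefore $Z$ has codimension greater than $\delta$.
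\end{proof}

\section{Distribution of the pull-backs: asymptotic behaviour}

We return to $k=\FF_q$ or $k=\CC$, and we keep the notation of \S\ref{par:setting}. We fix a free class $\beta^0$, and we assume that $\beta\in\CCC$ with $|\beta|$ large. Implied constants, and the meaning of ``large'', may depend on $C$ and $k$. The constants $\varepsilon_0$, $B$ and $\varepsilon$ do not. We put
\[
\delta=\lfloor\varepsilon_0|\beta|\rfloor,\qquad
s=\Bigl\lfloor\frac{\delta}{|I|+1}\Bigr\rfloor,\qquad
m=\Bigl\lfloor\frac{s}{2r^3}\Bigr\rfloor,\qquad
N_0=N-\dim\Bun ,
\]
where we may assume $\varepsilon_0\leqslant1$. We also put $c=c(m+c_0)$, so that $c\leqslant s/2+O(1)$.

\subsection{Comparison of the fibres}
For a variety $S$ over $\Bun$, let $M_S=M\times_{\Bun}S$ and $M_S^\circ=M^\circ\times_{\Bun}S$. The latter is smooth over $S$, of relative dimension $N_0$. In particular, for $b\in\Bun(k)$, the variety $M_b$ parametrises the points $x\in M$ together with an isomorphism $b\simeq\pi(x)$.

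\begin{ptn}\label{ptn:vanishing}
Let $\A^1\to\Bun^{\leqslant m+c_0}$ be a degeneration over $\bar k$. Then
\[
H^i(M^\circ_{\A^1},M^\circ_{\{0\}})=0\qquad\text{for }i<s-c.
\]
\end{ptn}

\begin{proof}
Let $\GGG$ be as in Proposition \ref{ptn:gap}. By smooth base change, the group in question is $H^i(M^\circ,\pi^*\GGG)$. Let $\Gm$ act on $V$ through $r\beta^0$. This action multiplies the isomorphism $\det x^*E\simeq\Lambda$ by an $r$-th power, which can be compensated by a scalar automorphism of $x^*E$. So $\pi$ descends to $[M/\Gm]$, and $Rj_*\pi^*\GGG$ descends to an object $K\in\Pv^{\geqslant-c}$ on $\mathscr P=[(V\setminus0)/\Gm]$.

Choose $s$ distinct points of $C$, and let $V'\subset V$ be the subspace of tuples vanishing at all of them. It has codimension at most $s|I|\leqslant\delta-s$. By Propositions \ref{ptn:local} and \ref{ptn:codim} and Lemma \ref{lem:lefschetz}, the complex $R\Gamma(\mathscr P,K)=R\Gamma([M^\circ/\Gm],\pi^*\GGG)$ lies in degrees at least $s-c$. The Gysin sequence of the torsor $M^\circ\to[M^\circ/\Gm]$ gives the same bound on $M^\circ$.
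\end{proof}

\begin{ptn}\label{ptn:compare}
For every $k$-variety $S$ over $\Bun^{\leqslant m}$ one has
\[
w\bigl([M_S]-[S][M_{b_m}]\bigr)\leqslant2\dim S+2N_0-s/2+O(1),
\]
with an implied constant which does not depend on $S$.
\end{ptn}

\begin{proof}
Apply Lemma \ref{lem:chain} at a generic point of $S$, spread out, and use Noetherian induction. The weight of a sum is at most the largest weight of its terms. So it is enough to consider a single degeneration $S\times\A^1\to\Bun^{\leqslant m+c_0}$ with $S$ smooth, and to bound the weight of $[M_{S\times1}]-[M_{S\times0}]$.

We have $M\setminus M^\circ\subset Z$. By \eqref{eq:cm}, the complement of $M^\circ_{S\times t}$ in $M_{S\times t}$ therefore has dimension at most $\dim S+N_0-\delta+c$, and we may replace $M$ by $M^\circ$. Consider the Gysin map
\[
H_c^{i-2}(M^\circ_{S\times0})(-1)\to H^i_c(M^\circ_{S\times\A^1}).
\]
Over each closed geometric point of $S$, the corresponding map is Poincar\'e dual to the restriction map in cohomology. By Proposition \ref{ptn:vanishing}, its cone lies in degrees at most $2N_0-(s-c)+O(1)$. By the Leray spectral sequence over $S$, the Gysin map is an isomorphism for $i>2\dim S+2N_0-(s-c)+O(1)$. This number thus bounds the weight of
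\[
[M^\circ_{S\times\A^1}]-\LL[M^\circ_{S\times0}]=(\LL-1)\bigl([M^\circ_{S\times1}]-[M^\circ_{S\times0}]\bigr),
\]
where we used that the family is constant over $\Gm$. Dividing by $\LL-1$ ends the proof.
\end{proof}

\subsection{Bounds on Betti numbers}
Let $M^{>m}\subset M$ be the closed subset where $\inst(x^*E)>m$. By \eqref{eq:tail}, the smoothness of $\pi$ outside $Z$ and Proposition \ref{ptn:codim}, we have
\begin{equation}\label{eq:cusp}
\dim M^{>m'}\leqslant N-m'+r^2\qquad\text{for }0\leqslant m'\leqslant m.
\end{equation}
We shall use a bound of Katz \cite[Theorem 12]{Katz}: if a closed subscheme of $\A^a$ is defined by $a'$ equations of degree at most $d$, the sum of its compactly supported Betti numbers is at most $3(d+2)^{a+a'}$.

\begin{lemma}\label{lem:betti}
There is a constant $B$, depending only on $X$ and $E$, such that:
\begin{enumerate}
\item if $\inst(b)\leqslant|\beta|$, the sum of the compactly supported Betti numbers of $M_b$ is at most $B^{|\beta|}$;
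\item if $k=\FF_q$, then $\#M^{>m}(\FF_q)=O(B^{|\beta|}q^{N-m})$.
\end{enumerate}
\end{lemma}

\begin{proof}
For large $|\beta|$, all vector spaces appearing below have dimension at most a fixed multiple of $|\beta|$, and all equations have bounded degree.

(1) We work over $\bar k$. Dualising a presentation of $E^\vee$, we get an exact sequence $0\to E\to A\to A'$, where $A$ and $A'$ are sums of line bundles. The map $A\to A'$ and the induced map $\det E\to\bigwedge^rA$ are given by matrices of polynomials $\Phi$ and $\psi$ on $\A^I$. If $b=(\EEE,\iota)$, then
\[
M_b=\bigl\{(x,\phi)\in M\times\Hom(\EEE,\TTT(A))\ :\ \Phi(x)\phi=0,\ \textstyle\bigwedge^r\phi=\psi(x)\iota\bigr\}.
\]
It remains to express the open condition $x\in M$. Let $u_0,\dots,u_t$ be sections of an ample line bundle $H$ on $X$ with no common zero. Let $\NNN$ be a line bundle of degree $2\deg\TTT(H)+2g$ on $C$, and fix two sections of $\NNN$ with no common zero. Consider the linear map
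\[
H^0(C,\NNN\otimes\TTT(H)^{-1})^{t+1}\to H^0(C,\NNN),\qquad(y_\nu)\mapsto\sum_\nu u_\nu(x)y_\nu .
\]
If both sections are in its image, then $x\in M$. Conversely, for $x\in M$ the map is surjective, because the Koszul complex presents the kernel sheaf as a quotient of copies of $\NNN\otimes\TTT(H)^{-2}$. Adding preimages of the two sections as new variables, we obtain an affine bundle over $M_b$ to which the bound of Katz applies.

(2) Let $\NNN'$ be a line bundle of degree $\lceil\mu-m\rceil+g$, and let $W\subset M$ be the locus where $\Hom(x^*E,\NNN')\neq0$. By Riemann--Roch, $M^{>m}\subset W\subset M^{>m-g-1}$. So $\dim W\leqslant N-m+O(1)$ by \eqref{eq:cusp}. Using a presentation of $E$ by sums of line bundles, we see that the pairs formed by $x\in M$ and a non-zero morphism $x^*E\to\NNN'$ make up an open subset of an affine variety of the above type. By B\'ezout's inequality, the sum of the degrees of the components of this variety is at most $B^{|\beta|}$. Linear projections do not increase degrees, so the same holds for the closure of $W$. Finally, an irreducible affine variety of dimension $a$ and degree $d$ contains at most $dq^a$ rational points.
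\end{proof}

\subsection{Main result}
For a vector bundle $\EEE$ on $C$, let $M(\EEE)\subset M$ be the locally closed subset where $x^*E\simeq\EEE$. Recall that $\tau$ is defined in \eqref{eq:siegel}.

\begin{thm}\label{thm:final}
Let $X$ be a smooth projective split toric variety over a field $k_0$ which is finite or equal to $\CC$. Let $E$ be a vector bundle of rank $r\geqslant2$ on $X$ and $\beta^0$ a free class for $E$. There exist an open cone $\CCC$ containing $\beta^0$ and constants $\varepsilon>0$ and $q_0$ with the following property.

Let $k$ be $\CC$ if $k_0=\CC$, and a finite extension $\FF_q$ of $k_0$ with $q\geqslant q_0$ otherwise. Let $C$ be a smooth projective geometrically connected curve over $k$, and let $\TTT$ be a $T$-torsor on $C$ of degree $\beta\in\CCC$, with $|\beta|$ large. Let $\EEE$ be a vector bundle of rank $r$ on $C$ with $\det\EEE\simeq\TTT(\det E)$ and $\inst(\EEE)\leqslant\varepsilon|\beta|$.
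\begin{enumerate}
\item If $k=\FF_q$, then, uniformly in $\TTT$ and $\EEE$,
\[
\frac{\#M(\EEE)(\FF_q)}{\#M(\FF_q)}=\frac{q-1}{\tau\,\#\Aut(\EEE)}\bigl(1+O(q^{-\varepsilon|\beta|})\bigr).
\]
\item If $k=\CC$, then $M(\EEE)$ is non-empty and irreducible, of codimension $h^1(C,\fsl(\EEE))$ in $M$, and in $\widehat R$ one has
\[
\frac{[M(\EEE)]}{[M]}=\frac{\LL-1}{\tau\,[\Aut(\EEE)]}\,(1+\mathfrak e),\qquad w(\mathfrak e)\leqslant-\varepsilon|\beta| .
\]
\end{enumerate}
\end{thm}

\begin{proof}
Choose $\varepsilon>0$ such that $4\varepsilon|\beta|\leqslant m$ for large $|\beta|$, and put $q_0=B^{1/\varepsilon}$.

(1) We write $\#W$ for $\#W(\FF_q)$. Proposition \ref{ptn:compare}, Lemma \ref{lem:betti}(1) and the trace formula give
\[
\#M_b=\#M_{b_m}+O(B^{|\beta|}q^{N-s/4})\qquad\text{for all }b\in\Bun^{\leqslant m}(\FF_q).
\]
Divide by $\#\Aut(b)$ and sum over $b$. The left side becomes $\#M-\#M^{>m}$, and the mass of $\Bun^{\leqslant m}$ is $\tau+O(q^{-m/2})$ by \eqref{eq:tail}. Using Lemma \ref{lem:betti}(2) and $\#M\leqslant q^N$, we obtain
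\[
\#M_b=\tau^{-1}\#M+O(B^{|\beta|}q^{N-m/2})=\tau^{-1}\#M+O(q^{N-\varepsilon|\beta|}).
\]
By the usual sieve \cite{Bou}, $q^{-N}\#M$ tends to the product, over the closed points of $C$, of the local densities of $U$ in $\A^I$. This product is positive, since $\A^I\setminus U$ has codimension at least two. So
\begin{equation}\label{eq:fibre}
\#M_b=\tau^{-1}\#M\,\bigl(1+O(q^{-\varepsilon|\beta|})\bigr).
\end{equation}
Summing over the $q-1$ isomorphisms $\iota:\det\EEE\simeq\Lambda$ gives $\#\Aut(\EEE)\cdot\#M(\EEE)$, whence the result.

(2) Write $\Bun^{\leqslant m}=[S/\GL_a]$ with $S$ a variety. Then $M_S$ is a $\GL_a$-torsor over $M\setminus M^{>m}$. Divide the estimate of Proposition \ref{ptn:compare} by $[\GL_a]$. Using \eqref{eq:tail}, \eqref{eq:cusp} and $\dim M_{b_m}\leqslant N_0$, we get
\[
w\bigl([M]-\tau[M_{b_m}]\bigr)\leqslant2N-m+O(1).
\]
Now take for $S$ the torsor of isomorphisms $\det\EEE\simeq\Lambda$, a copy of $\Gm$. Then $M_S$ is an $\Aut(\EEE)$-torsor over $M(\EEE)$. This group is special, being the group of units of a finite-dimensional algebra. Proposition \ref{ptn:compare} thus gives
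\[
w\bigl([\Aut(\EEE)][M(\EEE)]-(\LL-1)\tau^{-1}[M]\bigr)\leqslant2N_0-m+O(1),
\]
and the formula follows. In particular, the leading term of $[M_S]$ is $\LL^{N_0+1}$. So $M_S$ has exactly one component of dimension $N_0+1$, and none of larger dimension. As $\Bun$ is smooth, every component of $M_S$ has dimension at least $N_0+1$. Hence $M_S$ and $M(\EEE)$ are irreducible. The codimension of $M(\EEE)$ is $\dim\Bun+\dim\End(\EEE)-1=h^1(C,\fsl(\EEE))$.
\end{proof}

\begin{remark}\label{rem:uniform}
The cone $\CCC$ and the constants $\varepsilon$ and $q_0$ only depend on $X$, on $\beta^0$, on the constant $K$ of Proposition \ref{ptn:codim}, and on the sizes and degrees of the matrices used in Lemma \ref{lem:betti}. If $E$ is defined in characteristic zero, all these data spread out over a finitely generated ring, and so does the ampleness of $\gamma^*\AAA$. The same constants are then valid in all large characteristics. Together with Proposition \ref{ptn:free}, this proves the theorem of the introduction.
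\end{remark}

\subsection{Curves on projective bundles}
A morphism from $C$ to the projective bundle of lines in $E$ consists of a morphism $f:C\to X$ and a line subbundle of $f^*E$. In the next statement we leave out the morphisms $f$ for which $f^*E$ is very unstable, in the spirit of Peyre's freeness condition \cite{Pey}.

\begin{cor}\label{cor:manin}
In the situation of Theorem \ref{thm:final}(1), let $L$ be a line bundle on $C$ and put $\chi=\deg\Lambda-r\deg L+r(1-g)$. Assume that $\chi\geqslant-\varepsilon|\beta|/4$. Consider the pairs formed by a point $x\in M(\FF_q)$ with $\inst(x^*E)\leqslant\varepsilon|\beta|$ and a nowhere vanishing morphism $L\to x^*E$. Their number is
\[
\frac{q^\chi\,\#M(\FF_q)}{\zeta_C(r)}\bigl(1+O(q^{-\varepsilon|\beta|/4})\bigr).
\]
\end{cor}

\begin{proof}
Let $\rho(b)$ be the number of nowhere vanishing morphisms from $L$ to the bundle $b$. By \eqref{eq:fibre}, the number of pairs is
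\[
\bigl(1+O(q^{-\varepsilon|\beta|})\bigr)\frac{\#M(\FF_q)}{\tau}\sum_{\inst(b)\leqslant\varepsilon|\beta|}\frac{\rho(b)}{\#\Aut(b)} .
\]
The sum over all $b$ is given by Siegel's mean value formula. It is the mass of the groupoid of extensions by $L$ of bundles $Q$ of rank $r-1$ and determinant $\Lambda\otimes L^{-1}$. For fixed $Q$, the extensions have mass $q^{-\chi(Q^\vee\otimes L)}=q^{\chi+(2r-1)(g-1)}$. By \eqref{eq:siegel} in rank $r-1$, the full sum is $\tau q^\chi/\zeta_C(r)$.

The bound on morphisms between semistable bundles gives $\rho(b)\leqslant q^{e(b)+\max(\chi,0)+rg}$. By \eqref{eq:tail}, the terms with $\inst(b)>\varepsilon|\beta|$ contribute $O(q^{\max(\chi,0)-\varepsilon|\beta|/2})$, which is $O(q^{\chi-\varepsilon|\beta|/4})$.
\end{proof}

At a closed point of norm $q_v$, the local density of the projective bundle, with its convergence factor, is that of $X$ multiplied by $1-q_v^{-r}$. So the main term is the one predicted by Peyre \cite{Pey}. For the variety of Batyrev and Tschinkel, take $X=\PP^3$ and let $E$ be the kernel of $(y_i^3):\OOO^4\to\OOO(3)$. Remarks \ref{rem:examples} and \ref{rem:uniform} apply to it. A curve of bidegree $(a,b)$ has $\chi=3(a-b)+3(1-g)$, which gives the range announced in the introduction.

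\end{document}
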